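\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title[The Yamabe problem on punctured manifolds]{Chains of concentrations and the Yamabe problem on punctured manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

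\begin{abstract}
A \emph{singular Yamabe metric}, relative to a closed Riemannian manifold $M$ and a closed set $\Lambda\subset M$, is a complete conformal metric of constant scalar curvature on $M\setminus\Lambda$. We determine when such a metric with positive curvature exists for a finite nonempty set $\Lambda$. In every dimension $N\ge3$ it exists if and only if the Yamabe constant of $M$ is positive and $(M,\Lambda)$ is not the round sphere with one puncture. For manifolds other than the sphere, existence was known under a nondegeneracy hypothesis together with, for $N\ge6$, a vanishing condition on the Weyl tensor at the punctures. We regard $M\setminus\Lambda$ as a manifold of bounded geometry. The solution is a profile on $M$ plus, in each end, an infinite \emph{chain} of elementary concentrations with profiles on the cylinder at infinity. When $M$ is not the sphere, the Pohozaev invariants of the ends can be prescribed, provided that they are positive, small and in fixed ratios.
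\end{abstract}

\maketitle

\section{Introduction}

A \emph{singular Yamabe metric}, relative to a closed connected Riemannian manifold $(M,g)$ of dimension $N\ge3$ and a closed set $\Lambda\subset M$, is a complete metric on $M\setminus\Lambda$ that is conformal to $g$ and has constant scalar curvature. This paper concerns finite sets $\Lambda$ and positive curvature, normalized to be $N(N-1)$. Put
\[
\gamma=\frac{N-2}{2},\quad p=\frac{N+2}{N-2},\quad \kappa=\gamma(\gamma+1),\quad c_N=\frac{N-2}{4(N-1)},
\]
and let $L_g=-\Delta_g+c_NR_g$ be the conformal Laplacian. The metric $v^{4/(N-2)}g$ has the required curvature exactly when
\begin{equation}\label{eq:Y}
L_gv=\kappa v^p,\qquad v>0\quad\text{on }M\setminus\Lambda .
\end{equation}

For empty $\Lambda$ this is the Yamabe problem. It was solved by showing that the Yamabe constant satisfies $Y(M,g)<Y(S^N)$ unless $M$ is conformally the round sphere \cite{Au,S84,LP}. This inequality prevents a minimizing sequence from forming the bubbles described by Struwe \cite{St}. On noncompact manifolds the problem may have no complete solution \cite{Jin}, and there is a second source of noncompactness. For manifolds of bounded geometry it was described by Skrzypczak and Tintarev \cite{ST}, and at the critical exponent by Sandeep and Tintarev \cite{SaT}. A bounded sequence may shed \emph{elementary concentrations}, whose profiles are defined on \emph{manifolds at infinity}. A punctured manifold is conformal to one of the simplest manifolds of this class, namely one whose manifolds at infinity are all the round cylinder. Minimization, as in \cite{AB,Gr}, works by excluding concentrations. On a punctured manifold it cannot give a complete metric, because a solution of finite energy extends across the punctures. One has instead to keep infinitely many concentrations in equilibrium.

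This was first done by Schoen \cite{S88} on the sphere, and another proof is due to Mazzeo and Pacard \cite{MP99}. When $\Lambda$ is a submanifold of dimension between $1$ and $(N-2)/2$, solutions exist on every manifold with $Y(M,g)>0$ \cite{MP96}. For isolated points less is known. We quote the results closest to ours.

\begin{thm}\label{thm:known}
Let $\Lambda\subset M$ be finite and nonempty.

(i) \emph{(\cite{S88,CGS})} If $M$ is the round sphere, then \eqref{eq:Y} has a solution defining a complete metric if and only if $\Lambda$ has at least two points.

(ii) \emph{(Byde \cite{By}, Silva Santos \cite{SS})} Such a solution exists if $R_g=N(N-1)$, the number $N$ is not an eigenvalue of $-\Delta_g$, and the Weyl tensor vanishes on $\Lambda$ together with its derivatives of order at most $(N-6)/2$.
\end{thm}

The Weyl tensor of a generic metric in dimension $N\ge6$ vanishes nowhere, and then (ii) applies at no point. The nondegeneracy hypothesis can fail in every dimension. The local behaviour of singular solutions, on the other hand, is now well understood. Han, Jiang, Wang, Xiong and Zhang \cite{H1,H2} proved that for $N\le29$ every nonremovable isolated singularity is asymptotic to a Fowler solution, and gave counterexamples for $N\ge30$. The question that remains is on which manifolds, and at which points, complete solutions exist.

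We answer it completely. \emph{A complete solution exists if and only if $Y(M,g)>0$ and $(M,\Lambda)$ is not the round sphere with one puncture} (Theorem~\ref{thm:iff}). No condition on the dimension, the Weyl tensor or the linearized equation is needed. The main result, Theorem~\ref{thm:main}, also describes the solutions and prescribes their Pohozaev invariants.

We attach to a profile on $M$ a chain of bubbles running into each puncture. Consecutive bubbles attract each other, so the chain is under tension, and something has to hold its first bubble. Where the metric is sufficiently flat, the profile on $M$ does this. Elsewhere the curvature is the stronger force, and we show that it acts in the required direction. The degeneracy of the profile and of the curvature term is handled variationally. For this we work with finite chains, pull the last bubble with a constant force, and obtain estimates independent of the length.

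Several ingredients have precedents. Infinite chains of bumps appear in \cite{S88,Ma,ADGW}. Finite towers of bubbles balanced against the Weyl tensor appear in \cite{MPV}, and a bubble is glued to a degenerate solution in \cite{RV}. The second order effect of the metric on a bubble was studied in \cite{AM,Br}. We do not use the decomposition theorems of \cite{ST,SaT} themselves, but our linear theory follows their scheme of taking limits along moving base points.

Section~2 sets up the cylindrical ends. Section~3 studies the profiles, on $M$ and at infinity. Section~4 defines chains and states the main theorem. Section~5 contains the estimates for finite chains, and Section~6 the proof of the theorem. In Section~7 we deduce the existence criterion. The Appendix contains a second variation inequality and a finite-dimensional critical point lemma.

\section{Cylindrical ends and preliminary discussion}

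In Sections 2--6 we assume that $Y(M,g)>0$, that is, $L_g$ is positive definite, and that $M$ is not conformally the round sphere.

Let $a\in\Lambda$ and let $x$ be a chart centered at $a$. In this chart exactly one metric of the conformal class has determinant one. We write it as $\exp h$, where $h$ is a symmetric trace-free matrix function. Let $j_a\le\infty$ be the supremum, over all charts, of the order of vanishing of $h$ at the origin. Normal coordinates show that $j_a\ge2$.

\begin{defn}
The point $a$ is a \emph{Weyl point} if $2j_a\le\gamma$.
\end{defn}

Weyl points occur only for $N\ge10$. In these dimensions they include all points where the Weyl tensor is nonzero.

At a Weyl point we fix a chart in which the supremum is attained, put $j=j_a$, and write $h=H+O(|x|^{j+1})$ with $H$ a homogeneous polynomial of degree $j$. Then
\begin{equation}\label{eq:nogauge}
H\text{ is not the trace-free part of }(\partial_lX_m+\partial_mX_l)\text{ for any smooth }X.
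\end{equation}
Otherwise we could replace $X$ by its Taylor term of degree $j+1$, and the substitution $x\mapsto x-X(x)$ would raise the order of vanishing of $h$. At any other point of $\Lambda$ we fix a chart in which $h$ vanishes to an order greater than $\gamma/2$, and a real number $j\in(\gamma/2,\gamma)$ not exceeding that order. Thus $0<j<\gamma$ in all cases, and $2j\le\gamma$ exactly at Weyl points. The dependence of $j,h,H$ on $a$ is left out of the notation.

We choose $g$ in its conformal class so that $g=\exp h$ near each $a$. Outside a neighborhood of the origin we redefine $h$ so that it is a compactly supported trace-free field on $\R^N$.

Let $\varrho$ be a smooth positive function on $M_\Lambda=M\setminus\Lambda$ that equals $|x|$ near each $a$. The metric $\hat g=\varrho^{-2}g$ is complete and has bounded geometry. Put $L=L_{\hat g}$ and $\hat v=\varrho^\gamma v$. Then $L\hat v=\varrho^{\gamma+2}L_gv$, so \eqref{eq:Y} asks for a positive zero of
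\[
\cE(u)=Lu-\kappa u_+^p .
\]
This is the gradient of the functional
\[
J(u)=\int\Big(\frac12uLu-\frac{\kappa}{p+1}u_+^{p+1}\Big)dv_{\hat g}.
\]
We write $J_g(v)=J(\hat v)$.

In the coordinates $t=-\log|x|$, $\theta=x/|x|$, the end at $a$ is the part $t\ge t_0$ of the cylinder $\cC=\R\times S^{N-1}$. Its volume element is $dt\,d\theta$, and on it
\[
L=L_0+P,\qquad L_0=-\partial_t^2-\Delta_\theta+\gamma^2 .
\]
The operator $P$ is defined on all of $\cC$ and vanishes for large negative $t$. Let $P_1[h]$ and $P_2[h]$ be its linear and quadratic parts in $h$. All these operators are formally self-adjoint. The coefficients of $P$ are $O(e^{-jt})$ and those of $P-P_1[h]$ are $O(e^{-2jt})$, with all derivatives. We identify functions on $\cC$ and on $\R^N$ by $v\leftrightarrow|x|^\gamma v$. In the Euclidean picture
\begin{equation}\label{eq:P1}
P_1[h]v=\partial_l(h_{lm}\partial_mv)+c_N(\partial_l\partial_mh_{lm})v .
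\end{equation}

For a function $u$ on an end put
\[
\cH(u,t)=\int_{S^{N-1}}\Big(\frac{\gamma^2}{2}u^2-\frac12u_t^2+\frac12|\nabla_\theta u|^2-\frac{\kappa}{p+1}u_+^{p+1}\Big)d\theta .
\]
Then
\begin{equation}\label{eq:poh}
\frac{d}{dt}\cH(u,t)=\int_{S^{N-1}}\big(\cE(u)-Pu\big)u_t\,d\theta .
\end{equation}
For a bounded solution the limit $\cP_a(u)=\lim_{t\to\infty}\cH(u,t)$ therefore exists. It is the \emph{Pohozaev invariant} of the end, and it plays the role of the tension of the chain.

The reason for singling out Weyl points is the following. A bubble placed at $t=\tau$ interacts with a smooth profile on $M$ at order $e^{-\gamma\tau}$, and with the metric at order $e^{-2j\tau}$. At a Weyl point the second interaction is at least as large as the first, so it cannot be treated as an error.

\section{Profiles on the manifold and at infinity}

Put $\mu(y)=1+|y|^2$. The profiles at infinity are the functions
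\[
U_{\tau,y}(t,\theta)=2^\gamma\big(e^{t-\tau}+\mu(y)e^{\tau-t}-2y\cdot\theta\big)^{-\gamma},\qquad \tau\in\R,\ y\in\R^N .
\]
They solve $L_0U=\kappa U^p$. In the Euclidean picture they are the standard bubbles $\big(2\lambda/(\lambda^2+|x-\lambda y|^2)\big)^\gamma$ with $\lambda=e^{-\tau}/\mu(y)$. For bounded $y$, the function $U=U_{\tau,y}$ is comparable to $e^{-\gamma|t-\tau|}$, and its derivatives in $t,\theta,\tau,y$ are $O(U)$. Moreover
\begin{equation}\label{eq:tails}
\begin{aligned}
U&\sim2^\gamma e^{-\gamma(t-\tau)}&&\text{as }t-\tau\to+\infty,\\
U&\sim2^\gamma\mu(y)^{-\gamma}e^{\gamma(t-\tau)}&&\text{as }t-\tau\to-\infty,
\end{aligned}
\end{equation}
and these relations can be differentiated in $t$ and $\theta$. We write $\partial_0=\partial/\partial\tau$ and $\partial_\alpha=\partial/\partial y_\alpha$ for $1\le\alpha\le N$, and set
\[
Z_\alpha=\partial_\alpha U,\qquad \cL_U=L_0-p\kappa U^{p-1},\qquad A=2^{\gamma+1}\gamma|S^{N-1}| .
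\]

\begin{lem}\label{lem:bubble}
(i) The bounded solutions of $\cL_U\psi=0$ on $\cC$ are spanned by $Z_0,\dots,Z_N$. These functions are linearly independent on every open set.

(ii) $\kappa\int U^pe^{\gamma t}=Ae^{\gamma\tau}$ and $\kappa\int U^pe^{-\gamma t}=A\mu(y)^{-\gamma}e^{-\gamma\tau}$.

(iii) If $h$ is trace-free, and is either compactly supported or a polynomial of degree less than $\gamma$, then $\int Z_\alpha P_1[h]U=0$.
\end{lem}

\begin{proof}
A bounded solution corresponds to a solution of $\Delta\psi+N\psi=0$ on the round sphere minus two points, with singularities of order at most $\operatorname{dist}^{-\gamma}$. Since $\gamma<N-2$, these are removable, and $\psi$ is a first spherical harmonic. This gives (i). Part (ii) follows from Green's formula, \eqref{eq:tails} and $L_0e^{\pm\gamma t}=0$.

In the Euclidean picture, the matrix $c_N\partial_l\partial_m(U^2)-\partial_lU\partial_mU$ is a multiple of the identity. By \eqref{eq:P1}, $\int UP_1[h]U=0$ for every bubble $U$. Differentiating in the parameters gives (iii).
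\end{proof}

The profiles on $M$ are taken from a finite-dimensional family that contains all Yamabe minimizers. The construction is a saddle point reduction in the sense of \cite{Am}. For a subspace $E\subset L^2(M,g)$ let $\pi$ denote the orthogonal projection onto $E$.

\begin{prop}\label{prop:back}
There exist a finite-dimensional space $E\subset C_0^\infty(M_\Lambda)$, an open set $\cO\subset E$ and a smooth map $e\mapsto b_e$ from $\cO$ to the positive functions in $C^{2,1/2}(M)$ with the following properties, where $J_0(e)=J_g(b_e)$.

(i) $\pi b_e=e$, $L_gb_e-\kappa b_e^p\in E$, and $L_g-p\kappa b_e^{p-1}$ is positive definite on $E^\perp$.

(ii) There are a compact hypersurface $X_0\subset\cO$, possibly with boundary, and $r_0>0$ such that $(\omega,r)\mapsto e=(1+r)\omega$ is a local diffeomorphism from $X_0\times[-r_0,r_0]$ into $\cO$. In these coordinates $r\,\partial_rJ_0<0$ at $r=\pm r_0$. At each point of $\partial X_0\times[-r_0,r_0]$, the function $J_0$ has negative derivative along some vector tangent to $X_0$ and pointing into $X_0$.
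\end{prop}

\begin{proof}
Let $c_0$ be the infimum of $J_g$ over the positive $v$ with $J_g'(v)v=0$, and let $\cK$ be the set of minimizers. These are the Yamabe minimizers, normalized to solve \eqref{eq:Y} on $M$. Since $Y(M,g)<Y(S^N)$, the set $\cK$ is nonempty and compact in $H^{1,2}(M)$. By elliptic regularity it is compact in $C^{2,1/2}(M)$; see \cite{LP,St}.

Fix $B>\sup_{v\in\cK}\max v$. The form $L_g-p\kappa B^{p-1}$ is positive definite on the orthogonal complement of sufficiently many eigenfunctions of $L_g$. This remains true if the eigenfunctions are replaced by $L^2$-close functions in $C_0^\infty(M_\Lambda)$. Let $E$ be the span of the latter, and consider
\[
\Theta(v)=\pi v+(1-\pi)(L_gv-\kappa v^p),\qquad v\in C^{2,1/2}(M),\quad 0<v<B .
\]
If $\Theta(v)=\Theta(v')$, then $v-v'\in E^\perp$, and testing with $v-v'$ gives $v=v'$. The same argument shows that the differential of $\Theta$, a Fredholm operator of index zero, is injective. So $\Theta$ is a diffeomorphism onto an open subset of $C^{0,1/2}(M)$. Let $\cO$ be the intersection of this subset with $E$, and put $b_e=\Theta^{-1}(e)$. Then (i) holds, and $\cK=\{b_e:e\in\pi\cK\}$.

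We have $dJ_0(e)e'=\int(L_gb_e-\kappa b_e^p)e'\,dv_g$, and in particular $dJ_0(e)e=J_g'(b_e)b_e$. Also, $d^2J_0(e)[e,e]$ is the minimum of $J_g''(b_e)[v,v]$ under the constraint $\pi v=e$. Taking $v=b_e$ shows that this number is negative on $\pi\cK$. Hence near $\pi\cK$ the set $\Sigma=\{e:dJ_0(e)e=0\}$ is a smooth hypersurface transversal to the radial direction. On $\Sigma$ we have $J_0\ge c_0$, with equality exactly on $\pi\cK$. By Sard's theorem, $J_0|_\Sigma$ has regular values $c_1>c_0$ arbitrarily close to $c_0$. For such a value, the part $X_0$ of $\Sigma\cap\{J_0\le c_1\}$ near $\pi\cK$ is a compact manifold with boundary. Part (ii) now holds for small $r_0$.
\end{proof}

We increase $t_0$ so that all functions in $E$ vanish on the ends. From now on $e$ is given by a point of $X_0\times[-r_0,r_0]$.

Next we describe the effect of curvature at a Weyl point. Since $j<\gamma$, the function $P_1[H]U$ decays exponentially at both ends of $\cC$. By Lemma~\ref{lem:bubble} the equation
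\begin{equation}\label{eq:psi}
\cL_U\psi=-P_1[H]U
\end{equation}
has a solution $\psi\in H^{1,2}(\cC)$. The quantity
\begin{equation}\label{eq:F}
F=\frac12\int UP_2[H]U+\int\psi P_1[H]U+\frac12\int\psi\cL_U\psi
\end{equation}
does not depend on the choice of that solution.

\begin{prop}\label{prop:F}
At a Weyl point $a$ we have
\[
F(\tau,y)=-e^{-2j\tau}\mu(y)^{-2j}f_a(y),
\]
where $f_a$ is a strictly positive polynomial of degree at most $2j$. For every solution $\psi\in H^{1,2}(\cC)$ of \eqref{eq:psi},
\begin{equation}\label{eq:dF}
\partial_\alpha F=\int Z_\alpha P_2[H]U+\int\psi P_1[H]Z_\alpha-\frac{p(p-1)\kappa}{2}\int U^{p-2}\psi^2Z_\alpha .
\end{equation}
\end{prop}

\begin{proof}
The operators $\cL_U$ form a smooth Fredholm family with kernels of constant dimension. So any solution of \eqref{eq:psi} belongs to a smooth family of solutions. Since \eqref{eq:F} is stationary in $\psi$, differentiation gives \eqref{eq:dF}.

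For the bubble $U_{0,0}$, formula \eqref{eq:F} defines a quadratic form $\mathcal Q$ on all trace-free polynomial fields of degree at most $j$. Translating and dilating $\R^N$ gives $F(\tau,y)=\lambda^{2j}\mathcal Q(H(y+\cdot))$. Thus $f_a(y)=-\mathcal Q(H(y+\cdot))$ is a polynomial of degree at most $2j$. It is strictly positive by Lemma~\ref{lem:second} and \eqref{eq:nogauge}.
\end{proof}

Put $f_a=0$ if $a$ is not a Weyl point. Put $\beta_a=Ab_e(a)$ if $2j\ge\gamma$, and $\beta_a=0$ otherwise. Define
\begin{equation}\label{eq:rho}
\begin{aligned}
D_{a,1}&=\min(2j,\gamma),&\rho_{a,1}(y)&=\big(\beta_a+f_a(y)\big)\mu(y)^{-D_{a,1}},\\
D_{a,i}&=\gamma,&\rho_{a,i}(y)&=2^\gamma A\,\mu(y)^{-\gamma}\qquad(i\ge2).
\end{aligned}
\end{equation}
All the functions $\rho_{a,i}$ are strictly positive.

\begin{lem}\label{lem:R}
There are $R,c>0$ with the following property. For all $a,i,e$ and $|y|=R$ there is a unit vector $v$ such that $v\cdot y<0$ and $v\cdot\nabla\rho_{a,i}(y)\ge c$.
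\end{lem}

\begin{proof}
It suffices to find $R$ such that $\nabla\rho_{a,i}(y)\notin[0,\infty)y$ for $|y|=R$. We can then take $v$ in the direction of $\nabla\rho_{a,i}/|\nabla\rho_{a,i}|-y/|y|$ and use compactness.

The gradient of a negative power of $\mu$ is a negative multiple of $y$. So we only need to consider $\rho^*=f_a\mu^{-2j}$ at a Weyl point. The set $\{y:\nabla\rho^*(y)\in[0,\infty)y\}$ is semialgebraic. If it were unbounded, the curve selection lemma \cite[\S3]{Mi}, applied after an inversion, would give a curve in it along which $|y|$ increases to infinity. The function $\rho^*$ would be nondecreasing on this curve. This is impossible, since $\rho^*$ is positive and tends to zero at infinity.
\end{proof}

\section{Chains of concentrations. Formulation of the main result}

Fix numbers $\vartheta_a>0$, $a\in\Lambda$. With $R$ from Lemma~\ref{lem:R}, choose $K>1$ so that
\begin{equation}\label{eq:K}
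2\vartheta_a/K<D_{a,i}\,\rho_{a,i}(y)<K\vartheta_a/2\qquad\text{for all }a,i,e\text{ and }|y|\le R.
\end{equation}
Let $\chi_a$ be a smooth function with values in $[0,1]$, supported in the end at $a$ and equal to $1$ for $t\ge t_0+1$.

\begin{defn}\label{def:chain}
Let $\eps>0$ and $1\le k\le\infty$. An \emph{$\eps$-chain of length $k$} is a function on $M_\Lambda$ of the form
\[
W=\hat b_e+\sum_{a\in\Lambda}\sum_{i=1}^k\chi_aU_{\tau_{a,i},\,y_{a,i}},\qquad \tau_{a,i}=\ell_{a,1}+\dots+\ell_{a,i},
\]
where $|y_{a,i}|\le R$ and
\begin{equation}\label{eq:links}
K^{-1}\eps^2\le e^{-D_{a,i}\ell_{a,i}}\le K\eps^2 .
\end{equation}
\end{defn}

A chain has the shape of a profile decomposition, with one profile on $M$ and the others on the manifold at infinity. Here, however, the distances between the concentrations are large but fixed, and an infinite chain has infinite energy.

\begin{thm}\label{thm:main}
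Let $(M,g)$ be a closed connected manifold of dimension $N\ge3$ with $Y(M,g)>0$ that is not conformally the round sphere. Let $\Lambda\subset M$ be finite and nonempty, and let $\vartheta_a>0$ for $a\in\Lambda$. Then there are $\eps_0,C>0$ such that for every $\eps\in(0,\eps_0)$ there exist an $\eps$-chain $W$ of infinite length and a smooth solution $u$ of $Lu=\kappa u^p$ on $M_\Lambda$ with
\[
|u-W|\le C\eps,\qquad 0<\inf u\le\sup u<\infty,\qquad \cP_a(u)=\vartheta_a\eps^2\quad(a\in\Lambda).
\]
In particular, $u^{4/(N-2)}\hat g$ is a complete metric of bounded geometry on $M\setminus\Lambda$, conformal to $g$, with scalar curvature $N(N-1)$.
\end{thm}

\section{Auxiliary statements concerning finite chains}

In this section $W$ is an $\eps$-chain of finite length $k$, and $\eps$ is small. \emph{All constants and all terms $o(\cdot)$, as $\eps\to0$, are uniform in $k$ and in the parameters of the chain.} We omit the index $a$ and write $b=b_e$, $U_i=U_{\tau_i,y_i}$ and $Z_{i,\alpha}=\partial_{i,\alpha}U_i$. Here $\partial_{i,\alpha}$ is the derivative in $\tau_i$ or in a component of $y_i$, with the other $\tau_m$ fixed. Put $\tau_0=0$. The \emph{necks} of the chain are at
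\[
n_i=(\tau_{i-1}+\tau_i)/2\quad(1\le i\le k),\qquad n_{k+1}=\infty .
\]
We call the first bubble at a Weyl point \emph{exceptional}. By \eqref{eq:links}, $e^{-\gamma\ell_i}\le K\eps^2$ for all $i$, and
\begin{equation}\label{eq:exc}
e^{-j\tau_i}\asymp\eps\ \text{ for an exceptional bubble},\qquad e^{-j\tau_i}=o(\eps)\ \text{ otherwise}.
\end{equation}

Fix $\sigma>0$ with $\sigma<\gamma-j$ at every puncture. Let $t_*$ exceed $\tau_k+1$ for all chains with the given $\eps$ and $k$. Define a weight by $w=\min(1,e^{-\sigma(t-t_*)})$ on the ends and $w=1$ elsewhere, and put $\|f\|=\sup|f|/w$. Set
\[
\delta=\min(1,p-1),\qquad G=W^p-\hat b^p-\sum(\chi U_i)^p,\qquad \cR=\cE(W)-\cE(\hat b).
\]
Both $G$ and $\cR$ vanish off the ends, while $\cE(\hat b)$ vanishes on them.

\begin{lem}\label{lem:error}
We have $\|G\|\le C\eps^{1+\delta}$ and $|W^{p-1}-U_i^{p-1}|\,\chi U_i\le C\eps^{1+\delta}$. On each end,
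\begin{gather}
\cR=\chi\sum_iPU_i-\kappa G+O(\eps^2)\mathbf 1_{\{t\le t_0+1\}},\label{eq:R}\\
|PU_i|+|PZ_{i,\alpha}|\le Ce^{-j\tau_i}e^{-(\gamma-j)|t-\tau_i|}.\label{eq:PU}
\end{gather}
Consequently $\|\cR-\chi PU_1\|=o(\eps)$ on each end, and $\|\cR\|\le C\eps$.
\end{lem}

\begin{proof}
Apart from the cutoff, the terms of $W$ on an end are comparable to $e^{-\gamma|t-\tau_i|}$, $0\le i\le k$. At a given point let $V$ be the largest term and $V'$ the sum of the others. Then $V'\le CV$ and $VV'\le C\eps^2$, so $V^{p-1}V'\le C\eps^{1+\delta}$. For $t\ge\tau_k$ this product is at most $C\eps^2e^{-\gamma(t-\tau_k)}$. Both $|G|$ and $|W^{p-1}-U_i^{p-1}|\chi U_i$ are bounded by $CV^{p-1}V'$.

Formula \eqref{eq:R} holds because $\sum U_i$ and its derivatives are $O(\eps^2)$ where $0<\chi<1$. Estimate \eqref{eq:PU} follows from the decay of the coefficients of $P$. The last assertions follow from these estimates and \eqref{eq:exc}.
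\end{proof}

Fix a smooth $\zeta\ge0$ supported in $[-1,1]$ with $\zeta(0)=1$, and put $Y_{i,\alpha}=\zeta(t-\tau_i)Z_{i,\alpha}$. Let $\cY$ be the span of $\varrho^{\gamma+2}E$ and of all the $Y_{i,\alpha}$ on all ends. The space $\varrho^{\gamma+2}E$ and the groups $(Y_{i,\alpha})_\alpha$ have mutually disjoint supports. By Lemma~\ref{lem:bubble}(i), the matrices $(\int Y_{i,\alpha}Z_{i,\beta})_{\alpha,\beta}$ are uniformly positive definite. Put
\[
\cL=L-p\kappa W^{p-1}.
\]

Consider a sequence of chains with $\eps\to0$ and a sequence of base points in $M_\Lambda$. After passing to a subsequence, and translating in $t$ if the points leave every compact set, we are in one of three situations. In each of them $(\cL,\cY)$ converges locally to a pair $(\cL_\infty,\cY_\infty)$.
\begin{itemize}
\item[(A)] The points are bounded. The limit space is $M_\Lambda$, with $\cL_\infty=L-p\kappa\hat b^{p-1}$ and $\cY_\infty=\varrho^{\gamma+2}E$.
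\item[(B)] The points stay within bounded distance of a sphere $t=\tau_i$, where $i$ may vary. The limit space is $\cC$, with $\cL_\infty=\cL_U$ for some $U=U_{0,y}$, and $\cY_\infty$ is spanned by the functions $\zeta Z_\alpha$.
\item[(C)] The points move away from every compact set and from all these spheres. The limit space is $\cC$, with $\cL_\infty=L_0$ and $\cY_\infty=\{0\}$.
\end{itemize}

\begin{lem}\label{lem:limits}
Let $\psi$ be orthogonal to $\cY_\infty$, with $\cL_\infty\psi\in\cY_\infty$. Assume that $\psi$ is bounded, or in case \emph{(C)} that $|\psi|\le Ce^{\sigma|t|}$. Then $\psi=0$.
\end{lem}

\begin{proof}
In case (A), the function $v=\varrho^{-\gamma}\psi$ has removable singularities, lies in $E^\perp$, and satisfies $(L_g-p\kappa b^{p-1})v\in E$. So $v=0$ by Proposition~\ref{prop:back}(i). In case (B), testing with the $Z_\alpha$ gives $\cL_U\psi=0$. Then $\psi$ is a combination of the $Z_\alpha$, and orthogonality forces $\psi=0$. In case (C), expansion in spherical harmonics shows that a nonzero solution grows at least like $e^{\gamma|t|}$ in one direction.
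\end{proof}

\begin{lem}\label{lem:reduce}
There is a function $\phi\perp\cY$ such that $u=W+\phi$ satisfies
\begin{equation}\label{eq:red}
\cE(u)=\cE(\hat b)+\Xi,\qquad \Xi\in\cY,\qquad \|\phi\|+\|\nabla\phi\|+\sup|\Xi|\le C\eps .
\end{equation}
As an element of $H^{1,2}(M_\Lambda,\hat g)$, it is a $C^1$ function of the parameters. The functions $u$ are uniformly bounded in $C^{2,1/2}$.
\end{lem}

\begin{proof}
We first consider the linear problem
\[
\cL\phi=f+\Xi,\qquad \phi\perp\cY,\qquad\Xi\in\cY,
\]
and claim that $\|\phi\|+\sup|\Xi|\le C\|f\|$ whenever $\|\phi\|<\infty$. If not, there is a sequence with $\eps\to0$, $\|f\|\to0$ and $\|\phi\|+\sup|\Xi|=1$. Choose base points at which $|\phi|/w+|\Xi|\ge1/3$, and divide the equation by the value of $w$ there. In cases (A) and (B) this value is bounded below. By local elliptic estimates we obtain a limit $(\psi,\Xi_\infty)\ne0$ with $\cL_\infty\psi=\Xi_\infty$. This contradicts Lemma~\ref{lem:limits}.

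The operator $\cL$ is self-adjoint and tends to the coercive operator $L_0$ on each end. Hence the linear problem is Fredholm of index zero in $H^{1,2}$. If $\|f\|<\infty$, a solution in $H^{1,2}$ tends to zero at infinity, and comparison with $e^{-\sigma t}$ gives $\|\phi\|<\infty$. So the problem is uniquely solvable, with the stated bound.

The equation in \eqref{eq:red} reads $\cL\phi=Q(\phi)-\cR+\Xi$, where
\[
Q(\phi)=\kappa\big((W+\phi)_+^p-W^p-pW^{p-1}\phi\big).
\]
For bounded arguments, $|Q(\phi)-Q(\phi')|\le C(|\phi|+|\phi'|)^\delta|\phi-\phi'|$. Lemma~\ref{lem:error} and the contraction principle give a unique solution in a ball $\|\phi\|\le C\eps$. The implicit function theorem, applied in the norm $\|\phi\|+\|L\phi\|$, gives the $C^1$ dependence. The remaining bounds follow from local elliptic estimates.
\end{proof}

\begin{lem}\label{lem:philimit}
In case \emph{(C)}, and in case \emph{(B)} at a nonexceptional bubble, $\phi/\eps\to0$ in $C^1_{\rm loc}$. At an exceptional bubble, a subsequence of $e^{j\tau_1}\phi$ converges in $C^1_{\rm loc}$ to a solution $\psi\in H^{1,2}(\cC)$ of \eqref{eq:psi} with $U=U_{0,y}$.
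\end{lem}

\begin{proof}
We have $Q(\phi)=o(\eps)$. In the first two cases $\cR/\eps\to0$ locally by Lemma~\ref{lem:error}, and Lemma~\ref{lem:limits} applies to every limit of $\phi/\eps$.

At an exceptional bubble, $e^{j\tau_1}\cR\to P_1[H]U$ locally. So a limit $\psi$ of $e^{j\tau_1}\phi$ is bounded and satisfies $\cL_U\psi+P_1[H]U\in\cY_\infty$. Testing with the $Z_\alpha$ and using Lemma~\ref{lem:bubble}(iii) gives \eqref{eq:psi}. Then $L_0\psi$ decays exponentially, and hence so does the bounded function $\psi$.
\end{proof}

The forces on the bubbles are described by the function
\[
\cI=-\sum_{a\in\Lambda}\sum_{i=1}^ke^{-D_{a,i}\ell_{a,i}}\rho_{a,i}(y_{a,i}).
\]

\begin{lem}\label{lem:force}
We have $\int\cE(u)\,\chi Z_{i,\alpha}=\partial_{i,\alpha}\cI+o(\eps^2)$.
\end{lem}

\begin{proof}
It suffices to argue along a sequence as in case (B). Write $U=U_i$, $Z=Z_{i,\alpha}$ and $s=t-\tau_i$. By \eqref{eq:R}, and since $Z=O(\eps^2)$ for $t\le t_0+1$,
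\begin{align*}
\int\cE(u)\chi Z={}&-\kappa\int G\chi Z+\sum_m\int\chi^2Z\,PU_m\\
&+\int\phi\,\cL(\chi Z)-\int Q(\phi)\chi Z+O(\eps^4).
\end{align*}
We treat the four terms in turn.

\emph{The interaction term.} The integral of $|Z|$ over the complement of the annulus $n_i<t<n_{i+1}$ is $O(\eps)$, and $G=o(\eps)$. So only the annulus matters. There $W'=W-U$ satisfies $W'\le CU$ and $W'\le C\eps^2e^{\gamma|s|}$, and
\[
G=pU^{p-1}W'\big(1+O((W'/U)^\delta)\big).
\]
Since $p\gamma=\gamma+2$, we get $|GZ|\le C\eps^2e^{-2|s|}$. For bounded $s$, \eqref{eq:tails} gives
\[
W'=q_-e^{-\gamma t}+q_+e^{\gamma t}+o(\eps^2).
\]
Here $q_-=2^\gamma e^{\gamma\tau_{i-1}}$ if $i\ge2$, and $q_-=b(a)$ if $i=1$. Also $q_+=2^\gamma\mu(y_{i+1})^{-\gamma}e^{-\gamma\tau_{i+1}}$ if $i<k$, and $q_+=0$ if $i=k$. By dominated convergence and Lemma~\ref{lem:bubble}(ii),
\[
-\kappa\int G\chi Z=-\partial_{i,\alpha}\big(Aq_-\mu(y_i)^{-\gamma}e^{-\gamma\tau_i}+Aq_+e^{\gamma\tau_i}\big)+o(\eps^2).
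\]
By \eqref{eq:rho}, this equals $\partial_{i,\alpha}\cI+o(\eps^2)$ with the term containing $f_a$ left out. Note that if $i=1$ and $2j<\gamma$, then $e^{-\gamma\tau_1}=o(\eps^2)$, in agreement with $\beta_a=0$.

It remains to show that the other three terms add up to $\partial_\alpha F(\tau_1,y_1)+o(\eps^2)$ at an exceptional bubble, and to $o(\eps^2)$ otherwise.

\emph{The metric term.} For $m\ne i$ the integral is $O(e^{-j\tau_1}e^{-\gamma|\tau_m-\tau_i|})$, and the sum of these is $O(\eps^3)$. For $m=i$, Lemma~\ref{lem:bubble}(iii) gives $\int\chi^2ZP_1[h]U=O(\eps^4)$. Furthermore,
\[
|Z(P-P_1[h])U|\le Ce^{-2j\tau_i}e^{-2(\gamma-j)|s|}.
\]
By \eqref{eq:exc}, the metric term is $o(\eps^2)$ at a nonexceptional bubble. At an exceptional one, its product with $e^{2j\tau_1}$ converges to the first integral in \eqref{eq:dF}, taken at $(0,y)$.

\emph{The term linear in $\phi$.} Since $\cL_UZ=0$,
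\[
\cL(\chi Z)=\chi PZ-p\kappa(W^{p-1}-U^{p-1})\chi Z+O(\eps^2)\mathbf 1_{\{t\le t_0+1\}} .
\]
The middle term is bounded by $C\min(\eps^{1+\delta},e^{-\gamma|s|})$, so its integral is $o(\eps)$. As $\phi=O(\eps)$, only $\int\phi\chi PZ$ remains. By \eqref{eq:PU} it is $o(\eps^2)$ at a nonexceptional bubble. At an exceptional one, its product with $e^{2j\tau_1}$ converges to the second integral in \eqref{eq:dF}, by Lemma~\ref{lem:philimit}.

\emph{The nonlinear term.} We have $|Q(\phi)|\le C\phi^2$ if $p\ge2$, and $|Q(\phi)|\le CW^{p-2}\phi^2$ if $p<2$. Since $|\chi Z|\le C\chi U\le CW$, in both cases
\[
|Q(\phi)\chi Z|\le CU^\delta\phi^2\le C\eps^2e^{-\gamma\delta|s|}.
\]
By Lemma~\ref{lem:philimit} and dominated convergence, this term is $o(\eps^2)$ at a nonexceptional bubble. At an exceptional one it produces the last term of \eqref{eq:dF}.

Since $\partial_\alpha F(\tau_1,y)=e^{-2j\tau_1}\partial_\alpha F(0,y)$, the lemma follows.
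\end{proof}

Let $\cJ=J(W+\phi)$, regarded as a $C^1$ function of $e$, the $y_i$ and the $\ell_i$. Note that $\partial_{\ell_m}=\sum_{i\ge m}\partial_{\tau_i}$. Adding up the errors of Lemma~\ref{lem:force} along the chain would give a bound that depends on $k$. The identity \eqref{eq:poh} avoids this loss.

\begin{lem}\label{lem:grad}
We have $\partial_e\cJ=\partial_eJ_0+O(\eps)$ and
\[
\nabla_{y_i}\cJ=-e^{-D_i\ell_i}\nabla\rho_i(y_i)+o(\eps^2),\qquad
\partial_{\ell_i}\cJ=D_ie^{-D_i\ell_i}\rho_i(y_i)+o(\eps^2).
\]
\end{lem}

\begin{proof}
On an end write $\cE(u)=\sum c_{i,\beta}Y_{i,\beta}$ and $c_i=(c_{i,\beta})_\beta$. Since $\cE(u)\in\cY$, differentiating the relations $\phi\perp\cY$ gives
\begin{align}
\partial_e\cJ&=\int\cE(u)\,\partial_e\hat b,\label{eq:de}\\
\partial_{i,\alpha}\cJ&=\int\cE(u)\chi Z_{i,\alpha}-\sum_\beta c_{i,\beta}\int\phi\,\partial_{i,\alpha}Y_{i,\beta}.\label{eq:dz}
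\end{align}
The first assertion follows from \eqref{eq:de} and \eqref{eq:red}, because $\partial_e\hat b$ is integrable. Next,
\begin{equation}\label{eq:gram}
\int\cE(u)\chi Z_{i,\alpha}=\sum_\beta c_{i,\beta}\int Y_{i,\beta}Z_{i,\alpha}+O\Big(\sum_{m\ne i}e^{-\gamma|\tau_m-\tau_i|}|c_m|\Big).
\end{equation}
With Lemma~\ref{lem:force} this gives $c_i=O(\eps^2)$. Then \eqref{eq:dz} yields
\begin{equation}\label{eq:single}
\partial_{i,\alpha}\cJ=\partial_{i,\alpha}\cI+o(\eps^2),
\end{equation}
which contains the second assertion.

The derivative $\partial_{\tau_i}$ acts on $U_i$ and on $Y_{i,\beta}$ as $-\partial_t$. Sum \eqref{eq:dz}, with $\alpha=0$, over $i\ge m$ and integrate the last term by parts. With $V_m=\sum_{i\ge m}U_i$ we get
\begin{align*}
\partial_{\ell_m}\cJ&=-\int\cE(u)\chi\,\partial_tV_m-\int_{t>n_m}\cE(u)\,\phi_t\\
&=-\int_{t>n_m}\cE(u)\,u_t+\int\cE(u)\,\Gamma_m .
\end{align*}
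Here $\Gamma_m=\partial_t(W-V_m)$ for $t>n_m$, and $\Gamma_m=-\chi\,\partial_tV_m$ for $t<n_m$. Thus $|\Gamma_m|\le C\eps e^{-\gamma|t-n_m|}$. The function $u$ and its gradient decay at infinity, and $u$ is uniformly bounded in $C^2$. So \eqref{eq:poh} gives
\begin{equation}\label{eq:flux}
\partial_{\ell_m}\cJ=\cH(u,n_m)+O(e^{-jn_m})+\int\cE(u)\,\Gamma_m .
\end{equation}
The last term is $O(\eps^3)$.

Fix an integer $m_0$ with $m_0>2+\gamma/j$ at every puncture. For $m\ge m_0$ we have $e^{-jn_m}=o(\eps^2)$. Near $t=n_m$, relations \eqref{eq:tails} and Lemma~\ref{lem:philimit} give, in $C^1$,
\[
u=2^\gamma e^{-\gamma(t-\tau_{m-1})}+2^\gamma\mu(y_m)^{-\gamma}e^{\gamma(t-\tau_m)}+o(\eps),
\]
and both main terms are $O(\eps)$. Therefore
\begin{align*}
\cH(u,n_m)&=2\gamma^2|S^{N-1}|\,4^\gamma\mu(y_m)^{-\gamma}e^{-\gamma\ell_m}+o(\eps^2)\\
&=\gamma e^{-\gamma\ell_m}\rho_m(y_m)+o(\eps^2).
\end{align*}
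This proves the third assertion for $m\ge m_0$. For $m<m_0$ we write
\[
\partial_{\ell_m}=\partial_{\tau_m}+\dots+\partial_{\tau_{m_0-1}}+\partial_{\ell_{m_0}},
\]
omitting terms with index greater than $k$, and apply \eqref{eq:single} at most $m_0$ times.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\emph{Step 1.} Let $k$ be finite. The parameters of the $\eps$-chains of length $k$ form a product $X\times I$. Here $X$ is the product of $X_0$ and the balls $|y_{a,i}|\le R$. The cube $I$ is the product of $[-r_0,r_0]$ and the intervals \eqref{eq:links} for the $\ell_{a,i}$. Consider
\[
\Phi=\cJ-\eps^2\sum_{a}\vartheta_a\tau_{a,k}=\cJ-\eps^2\sum_{a,i}\vartheta_a\ell_{a,i}.
\]
By Lemma~\ref{lem:grad}, the following statements hold for all $\eps$ below a bound that does not depend on $k$.
\begin{itemize}
\item On $\partial X_0$, the function $\Phi$ decreases along an inward vector. At $r=\pm r_0$ it decreases in the outward direction. This follows from Proposition~\ref{prop:back}(ii).
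\item On a sphere $|y_{a,i}|=R$ it decreases along an inward vector, by Lemma~\ref{lem:R}.
\item By \eqref{eq:K}, $\partial_{\ell_{a,i}}\Phi$ is positive at the left endpoint of the interval for $\ell_{a,i}$ and negative at the right endpoint. So $\Phi$ decreases in the outward direction at both.
\end{itemize}
By Lemma~\ref{lem:box}, $\Phi$ has a critical point. Let $W_k$ be the corresponding chain and $u_k=W_k+\phi_k$. At this point
\begin{equation}\label{eq:crit}
\partial_e\cJ=0,\qquad \partial_{i,\alpha}\cJ=0\quad(i<k),\qquad \partial_{\ell_{a,m}}\cJ=\vartheta_a\eps^2\quad(m\le k).
\end{equation}

\emph{Step 2.} Fix $\eps$ and let $k\to\infty$. Along a diagonal subsequence, all parameters and all coefficients $c_i$ converge, and $u_k\to u$ in $C^2_{\rm loc}(M_\Lambda)$. The limit parameters define an $\eps$-chain $W$ of infinite length, with $|u-W|\le C\eps$. Moreover
\[
\cE(u)=\varrho^{\gamma+2}\xi+\sum c_{i,\beta}Y_{i,\beta}
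\]
with $\xi\in E$ and bounded coefficients $c_i$.

By \eqref{eq:dz}, \eqref{eq:gram} and \eqref{eq:crit}, on each end
\[
|c_i|\le C\sum_{m\ne i}e^{-\gamma|\tau_m-\tau_i|}|c_m|
\]
for $i<k$. In the limit this holds for every $i$. Hence $\sup|c_i|\le C\eps^2\sup|c_i|$, and all the $c_i$ vanish if $\eps$ is small. Passing to the limit in \eqref{eq:de} now gives $\int\xi\,\partial_eb_e\,dv_g=0$. Since $\pi b_e=e$, this means $\xi=0$. Thus $Lu=\kappa u_+^p$ on $M_\Lambda$.

\emph{Step 3.} The function $v=\varrho^{-\gamma}u$ satisfies $L_gv\ge0$ on $M_\Lambda$ and $|v|\le C|x|^{-\gamma}$ near $\Lambda$. Let $G_\Lambda>0$ be the sum of the Green functions of $L_g$ with poles in $\Lambda$. It grows like $|x|^{-2\gamma}$, so $v+\eta G_\Lambda\to+\infty$ at $\Lambda$ for every $\eta>0$. Since $L_g$ is positive definite, the maximum principle gives $v+\eta G_\Lambda\ge0$. Hence $u\ge0$.

On the spheres $t=\tau_{a,i}$ we have $u\ge W-C\eps\ge c>0$. By \eqref{eq:links}, every point of $M_\Lambda$ lies within a bounded distance, depending on $\eps$, of one of these spheres. The bounded function $u$ solves a linear equation with bounded coefficients on a manifold of bounded geometry. Harnack's inequality therefore gives $\inf u>0$. By Schauder estimates, $u$ is smooth and all its derivatives are bounded. So $u^{4/(N-2)}\hat g$ is uniformly equivalent to $\hat g$, is complete, and has bounded geometry.

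\emph{Step 4.} Fix $a$ and $m$, and apply \eqref{eq:flux} to $u_k$. The left side equals $\vartheta_a\eps^2$ by \eqref{eq:crit}. The functions $\cE(u_k)$ are uniformly bounded and tend to zero pointwise, so the last term of \eqref{eq:flux} tends to zero. We obtain
\[
|\cH(u,n_m)-\vartheta_a\eps^2|\le Ce^{-jn_m}.
\]
Letting $m\to\infty$ gives $\cP_a(u)=\vartheta_a\eps^2$. The theorem is proved. \hfill$\Box$

\section{The existence criterion on punctured manifolds}

We now drop the standing assumptions on $M$.

\begin{thm}\label{thm:iff}
Let $(M,g)$ be a closed connected manifold of dimension $N\ge3$, and let $\Lambda\subset M$ be finite and nonempty. The following are equivalent.

(i) $M\setminus\Lambda$ carries a complete metric of constant positive scalar curvature conformal to $g$.

(ii) $Y(M,g)>0$, and if $M$ is conformally the round sphere then $\Lambda$ has at least two points.
\end{thm}

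\begin{proof}
For the sphere this is Theorem~\ref{thm:known}(i). For other manifolds, (ii) implies (i) by Theorem~\ref{thm:main}.

Conversely, let $v$ solve \eqref{eq:Y} and let $\varphi\in C_0^\infty(M_\Lambda)$. Testing the equation with $\varphi^2/v$ gives
\[
\int\big(|\nabla\varphi|^2+c_NR_g\varphi^2\big)dv_g\ge\kappa\int v^{p-1}\varphi^2\,dv_g .
\]
Since $N\ge3$, such functions $\varphi$ are dense in $H^{1,2}(M)$. By Fatou's lemma the inequality holds for the first eigenfunction of $L_g$. So the first eigenvalue is positive, that is, $Y(M,g)>0$.
\end{proof}

\begin{rem}
When $M$ is not the sphere, Theorem~\ref{thm:main} gives a continuum of complete solutions, distinguished by their Pohozaev invariants. The ratios of these invariants are arbitrary, since each chain is held by the manifold and does not have to be balanced against the others. The proof uses the finiteness of $\Lambda$, and we make no claim about general closed singular sets.
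\end{rem}

\section{Appendix}

\subsection{Second variation at the round sphere}

Consider the functional
\[
\cS(\tilde g)=\int\Big(\frac{c_N}{2}R_{\tilde g}-\frac{\kappa}{p+1}\Big)dv_{\tilde g}
\]
on metrics on $S^N$. The unit round metric $g_S$ is a critical point. Its Hessian $\cS''$ is a continuous form on symmetric tensors of class $H^{1,2}$. We use the following classical facts \cite[Chapter 4, \S G]{Be}. Every such tensor can be written as
\[
S=S^{TT}+\operatorname{Lie}_Xg_S+\varphi g_S,
\]
with $S^{TT}$ trace-free and divergence-free, $X\in H^{2,2}$ and $\varphi\in H^{1,2}$. Lie derivatives lie in the null space of $\cS''$. The first and third summands are $\cS''$-orthogonal. Finally, $\cS''[S^{TT},S^{TT}]$ is a negative multiple of $\int(|\nabla S^{TT}|^2+2|S^{TT}|^2)$.

\begin{lem}\label{lem:second}
Let $H$ be a symmetric trace-free polynomial field on $\R^N$ of degree less than $\gamma$, and let $U$ be a bubble. Then the number $F$ in \eqref{eq:F} is nonpositive. It vanishes only if $H$ is the trace-free part of $(\partial_lX_m+\partial_mX_l)$ for a smooth vector field $X$ on $\R^N$.
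\end{lem}

\begin{proof}
We work in the Euclidean picture, where $g_S=U^{4/(N-2)}dx^2$. Suppose first that $H$ and $\psi$ are arbitrary smooth compactly supported data, with $H$ trace-free. Then the right side of \eqref{eq:F} is the coefficient of $\eta^2$ in
\[
\cS\big((U+\eta\psi)^{4/(N-2)}\exp(\eta H)\big).
\]
Since $g_S$ is critical, this coefficient equals $\frac12\cS''[S,S]$, where
\[
S=U^{4/(N-2)}H+\frac{4}{N-2}\,\frac{\psi}{U}\,g_S .
\]
Now let $H$ be a polynomial of degree $d<\gamma$. Near the point at infinity of $S^N$, the tensor $U^{4/(N-2)}H$ and its gradient are $O(\operatorname{dist}^{-d})$ and $O(\operatorname{dist}^{-d-1})$. As $2d+2<N$, this tensor is the $H^{1,2}$-limit of its cutoffs. Also, $\psi/U$ ranges over $H^{1,2}(S^N)$ as $\psi$ ranges over $H^{1,2}(\cC)$. So the identity extends to these data.

Equation \eqref{eq:psi} says that $\cS''[S,\varphi'g_S]=0$ for all $\varphi'\in H^{1,2}(S^N)$. In the decomposition of $S$ we therefore have $\cS''[\varphi g_S,\varphi g_S]=0$. Hence
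\[
F=\tfrac12\cS''[S^{TT},S^{TT}]\le0 .
\]
If $F=0$, then $S^{TT}=0$, and $H$ is the trace-free part of $(\partial_lX_m+\partial_mX_l)$. This system for $X$ is overdetermined elliptic, so $X$ is smooth on $\R^N$.
\end{proof}

\subsection{Critical points in a box}

The last lemma is a form of the Wa\.zewski principle; see \cite{Co}.

\begin{lem}\label{lem:box}
Let $X$ be a nonempty finite product of compact manifolds with possibly empty boundary, and let $I$ be a cube. Let $\Phi$ be of class $C^1$ near $X\times I$. Assume the following at each point of $X\times I$. If the component in a factor of $X$ is a boundary point, then $\Phi$ has negative derivative along some inward vector of that factor. If a coordinate of $I$ is an endpoint, then $\Phi$ has negative derivative in the outward direction of that coordinate. Then $\Phi$ has a critical point in $X\times I$.
\end{lem}

\begin{proof}
Suppose not. At each point we can find a vector along which $\Phi$ has negative derivative, which points strictly inward across every face of $X$ through the point, and which points strictly outward across every face of $I$ through it. At a boundary point we take the sum of the given vectors, and at an interior point any descent direction. These conditions are open and convex, so a partition of unity gives a smooth vector field satisfying them everywhere.

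By compactness, $\Phi$ decreases along its trajectories at a uniform rate. So every trajectory leaves $X\times I$, and it can do so only through $X\times\partial I$. By transversality, the exit point depends continuously on the initial point. This gives a retraction of $X\times I$ onto $X\times\partial I$. Restricting it to $\{x\}\times I$ and projecting to $I$, we obtain a retraction of a cube onto its boundary, which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} K. Akutagawa, B. Botvinnik, \emph{Yamabe metrics on cylindrical manifolds}, Geom. Funct. Anal. 13 (2003), 259--333.

\bibitem{Am} H. Amann, \emph{Saddle points and multiple solutions of differential equations}, Math. Z. 169 (1979), 127--166.

\bibitem{AM} A. Ambrosetti, A. Malchiodi, \emph{A multiplicity result for the Yamabe problem on $S^n$}, J. Funct. Anal. 168 (1999), 529--561.

\bibitem{ADGW} W. Ao, A. DelaTorre, M. Gonz\'alez, J. Wei, \emph{A gluing approach for the fractional Yamabe problem with isolated singularities}, J. Reine Angew. Math. 763 (2020), 25--78.

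\bibitem{Au} T. Aubin, \emph{\'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire}, J. Math. Pures Appl. 55 (1976), 269--296.

\bibitem{Be} A. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Br} S. Brendle, \emph{Convergence of the Yamabe flow in dimension 6 and higher}, Invent. Math. 170 (2007), 541--576.

\bibitem{By} A. Byde, \emph{Gluing theorems for constant scalar curvature manifolds}, Indiana Univ. Math. J. 52 (2003), 1147--1199.

\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. 42 (1989), 271--297.

\bibitem{Co} C. Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conference Series 38, Amer. Math. Soc., 1978.

\bibitem{Gr} N. Gro{\ss}e, \emph{The Yamabe equation on manifolds of bounded geometry}, Comm. Anal. Geom. 21 (2013), 957--978.

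\bibitem{H1} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong, L. Zhang, \emph{Isolated singularities of solutions to the Yamabe equation in higher dimensions I}, arXiv:2609.28323.

\bibitem{H2} Z.-C. Han, Q. Jiang, H.-Y. Wang, J. Xiong, L. Zhang, \emph{Isolated singularities of solutions to the Yamabe equation in higher dimensions II}, arXiv:2610.24703.

\bibitem{Jin} Z. Jin, \emph{A counterexample to the Yamabe problem for complete noncompact manifolds}, Lecture Notes in Math. 1306, Springer, 1988, 93--101.

\bibitem{LP} J. Lee, T. Parker, \emph{The Yamabe problem}, Bull. Amer. Math. Soc. 17 (1987), 37--91.

\bibitem{Ma} A. Malchiodi, \emph{Some new entire solutions of semilinear elliptic equations on $\R^n$}, Adv. Math. 221 (2009), 1843--1909.

\bibitem{MP96} R. Mazzeo, F. Pacard, \emph{A construction of singular solutions for a semilinear elliptic equation using asymptotic analysis}, J. Differential Geom. 44 (1996), 331--370.

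\bibitem{MP99} R. Mazzeo, F. Pacard, \emph{Constant scalar curvature metrics with isolated singularities}, Duke Math. J. 99 (1999), 353--418.

\bibitem{Mi} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, Princeton Univ. Press, 1968.

\bibitem{MPV} F. Morabito, A. Pistoia, G. Vaira, \emph{Towering phenomena for the Yamabe equation on symmetric manifolds}, Potential Anal. 47 (2017), 53--102.

\bibitem{RV} F. Robert, J. V\'etois, \emph{Sign-changing solutions to elliptic second order equations: glueing a peak to a degenerate critical manifold}, Calc. Var. Partial Differential Equations 54 (2015), 693--716.

\bibitem{SaT} K. Sandeep, C. Tintarev, \emph{Profile decomposition of Struwe--Solimini for manifolds with bounded geometry}, arXiv:1901.10427.

\bibitem{S84} R. Schoen, \emph{Conformal deformation of a Riemannian metric to constant scalar curvature}, J. Differential Geom. 20 (1984), 479--495.

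\bibitem{S88} R. Schoen, \emph{The existence of weak solutions with prescribed singular behavior for a conformally invariant scalar equation}, Comm. Pure Appl. Math. 41 (1988), 317--392.

\bibitem{SS} A. Silva Santos, \emph{A construction of constant scalar curvature manifolds with Delaunay-type ends}, Ann. Henri Poincar\'e 10 (2010), 1487--1535.

\bibitem{ST} L. Skrzypczak, C. Tintarev, \emph{Defect of compactness for Sobolev spaces on manifolds with bounded geometry}, arXiv:1804.07950.

\bibitem{St} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. 187 (1984), 511--517.

\end{thebibliography}

\end{document}
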